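\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{RE}{Running Example}

\def\bC{\mathbb C}\def\bQ{\mathbb Q}\def\bR{\mathbb R}\def\bZ{\mathbb Z}
\def\bP{\mathbb P}\def\bL{\mathbb L}\def\bM{\mathbb M}\def\bG{\mathbb G}
\def\cL{\mathcal L}\def\cQ{\mathcal Q}\def\cU{\mathcal U}\def\cO{\mathcal O}
\def\cC{\mathcal C}\def\cH{\mathcal H}\def\cV{\mathcal V}\def\cF{\mathcal F}
\def\fm{\mathfrak m}\def\fd{\mathfrak d}\def\fe{\mathfrak e}\def\fn{\mathfrak n}
\def\fso{\mathfrak{so}}\def\fsp{\mathfrak{sp}}\def\fsl{\mathfrak{sl}}
\def\ot{\otimes}\def\op{\oplus}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Res}{Res}
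\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}

\title{Algebraic surfaces and the adjoint domain of type $E_7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The largest exceptional Mumford--Tate domain for Hodge structures of weight two is an open orbit in the adjoint variety of $E_7$, with Hodge numbers $(12,32,12)$. We show that it is realized by algebraic surfaces. The surfaces are built explicitly from a plane quartic and a line, and a rational summand of their second cohomology has Mumford--Tate group of type $E_7$ and arithmetic monodromy. This settles the $E_7$ case of a problem of Kerr and Robles. Together with earlier work, it shows that $E_8$ is the only exceptional type absent from the monodromy of families of surfaces.
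\end{abstract}

\maketitle

\section{Introduction}

This paper compares
\begin{itemize}
\item the Mumford--Tate (MT) domains that representation theory allows for Hodge structures of weight two
\end{itemize}
with
\begin{itemize}
\item the MT domains that are actually reached by algebraic surfaces.
\end{itemize}
In weight one, the classification of Satake and Deligne \cite{DeS} leaves no room for exceptional groups. In weight two there is room. Kerr and Robles \cite{KR} single out four exceptional non-classical domains, the MT domains in the adjoint varieties of $G_2$, $F_4$, $E_6$ and $E_7$. The Hodge numbers on the smallest representations are
\[
 (2,3,2),\qquad (6,14,6),\qquad (6,15,6),\qquad (12,32,12).
\]
They had a geometric source only for the first, and left open the problem of finding one for the others.

The $G_2$ domain is reached by elliptic surfaces of Katz \cite{Ka}; see da Silva \cite{dS}. Kr\"amer, Litt and Maculan \cite{KLiM} recently obtained $E_6$ from the cohomology of Fano surfaces of cubic threefolds, twisted by characters of large order, and $F_4$ from suitable characters of order two. They ask for comparably explicit constructions for the other exceptional groups. Motives of type $E_7$ were first constructed by Yun \cite{Yun}, but his local systems have a regular unipotent local monodromy, so they are far from weight two. F\ae rgeman's work on rigid local systems \cite{Fa} gives no control on the dimension of the varieties involved. Kr\"amer, Lehn and Maculan \cite{KLeM} have shown, under mild hypotheses, that smooth subvarieties of abelian varieties provide no $E_7$ analog of the Fano surface.

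In this paper we find such an analog. It is a surface with eight nodes, and it carries a local system that is ramified at the nodes.

\begin{theorem}\label{T:main}
There exist a smooth projective family of surfaces $\pi:\mathcal Y\to B$ over a smooth connected complex variety, and a rational subvariation of Hodge structure $\cH\subset R^2\pi_*\bQ$, with the following properties.
\begin{enumerate}
\item[(a)] $\cH_\bC\cong\cV\op\cV$, where $\cV$ is irreducible with Hodge numbers $(12,32,12)$.
\item[(b)] The generic MT group of $\cH$ is $\bG_m\cdot G$, where $G$ is a simply connected $\bQ$--form of $E_7$ with real form $E_{7(-5)}$. The MT domain is the one in the adjoint variety $E_7/P_1$.
\item[(c)] The monodromy group is an arithmetic subgroup of $G$.
\end{enumerate}
\end{theorem}

The doubling in (a) cannot be avoided. The $56$--dimensional representation is symplectic, while a polarization in weight two is symmetric, so $\cV$ has no real structure.

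\begin{corollary}\label{C:exc}
An exceptional complex simple Lie algebra is a factor of the monodromy algebra of $R^2\pi_*\bC$, for some smooth projective family of surfaces $\pi$, if and only if it is not $\fe_8$.
\end{corollary}

\begin{center}\line(1,0){150}\end{center}

We now describe the surfaces and the two halves of the proof.

\subsection*{The surfaces}
Let $Q=\{f=0\}\subset\bP^2$ be a smooth quartic, and let $\ell$ be a general line, meeting $Q$ in $p_1,\dots,p_4$. The pair has eight moduli. Let $e:E\to\ell$ be the double cover branched at the $p_i$. A divisor $D\in\Sym^2Q$ spans a line $\lambda_D$, and we set
\begin{equation}\label{E:S}
 S\ =\ \{(D,x)\in\Sym^2Q\times E\ |\ e(x)\in\lambda_D\}.
\end{equation}
This surface has eight nodes; let $S^\circ$ be its smooth locus. Take a rank one local system $\cL$ on $Q\setminus\ell$ with monodromy $-1$ at each $p_i$, and a rank one local system $\chi$ on $E$. There is a local system $\bL$ on $S^\circ$ whose stalk at a general point $(p+q,x)$ is $\cL_p\ot\cL_q\ot\chi_x$. If $\cL$ and $\chi$ have finite order, then
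\[
 V\ =\ H^2(S^\circ,\bL)
\]
is the fibre of a complex variation of Hodge structure $\cV$ over a finite cover of an open set in the space of quartics.

\begin{theorem}\label{T:E7}
Let $\cL$ and $\chi$ have finite order. Then $\cV$ has Hodge numbers $(12,32,12)$. If $\cL^2$ and $\chi^2$ are both nontrivial, then the connected algebraic monodromy group of $\cV$ is $E_7$, acting by its $56$--dimensional representation.
\end{theorem}

Some hypothesis is needed: for $\chi=1$ the variation is reducible (Lemma \ref{L:push}).

\begin{RE}
Let $\cL$ and $\chi$ both have order four. Then $\bL$ defines a cyclic cover $Y\to S$ of degree four, branched only at the nodes, and $Y$ is smooth. These are the surfaces of Theorem \ref{T:main}.
\end{RE}

\subsection*{The quartic invariant}
The surface $S$ lies in the abelian fourfold $\mathrm{Jac}(Q)\times E$. As in \cite{LS,KLiM}, we bound the monodromy from above by a Tannaka group for the convolution of perverse sheaves. Invariant tensors come from the zero fibre of a sum map. Kr\"amer \cite{Kr} uses this principle for the cubic form of $E_6$. Here the quartic form of $E_7$ comes from an identity between resultants (\S\ref{S:four}).

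\subsection*{Boundary components}
The lower bound has to hold for characters of order four, so arguments with generic characters are of no use. We let $Q$ acquire a node. The limit contains the twisted cohomology of a curve of genus seven, whose monodromy algebra we show to be $\fso_{12}$. A second node then forces all of $\fe_7$ (\S\ref{S:lower}).

\subsection*{Future work}
We do not determine the rank of the period map. It is at most $8$, whereas the domain contains horizontal submanifolds of dimension $16$. We also leave aside the adjoint domain of $E_8$, which requires weight four.

\section{Preliminaries}

\subsection{The group $E_7$}\label{S:E7}
We let the simply connected group $E_7$ act on its $56$--dimensional representation $V$. It is the stabilizer of a symplectic form and a quartic form, and its normalizer in $\GL(V)$ is $\bG_m\cdot E_7$. We use the following standard facts; see \cite{Dy} and \cite[\S\S2.5, 5.4--5.6]{KR}.

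\smallskip\noindent\textbf{(a)} If roots have square length $2$, then $\sum_w w(\mathtt E)^2=12(\mathtt E,\mathtt E)$, the sum being over the weights of $V$. So a semisimple $\mathtt E\in\fe_7$ with eigenvalues $1,0,-1$ of multiplicities $12,32,12$ is a coroot. The corresponding MT domain is open in the adjoint variety $E_7/P_1$. Its real group is $E_{7(-5)}$, of real rank four.

\smallskip\noindent\textbf{(b)} The algebra $\fe_7$ contains no $\fsp_{12}$. Its subalgebras $\fso_{12}$ are all conjugate, each has a root $\fsl_2$ as centralizer, and
\[
 \fe_7=\fso_{12}\op\fsl_2\op(\mathbf{32}\ot\mathbf 2),\qquad V=(\mathbf{12}\ot\mathbf 2)\op\mathbf{32}' .
\]
A proper semisimple subalgebra containing $\fso_{12}$ is therefore $\fso_{12}$ or $\fso_{12}\op\fsl_2$. Indeed, a single copy of $\mathbf{32}$ would lie in the kernel of the restricted Killing form.

\smallskip\noindent\textbf{(c)} A root vector $N$ has rank $12$ on $V$. Its centralizer is $\Spin_{12}\ltimes R_N$, where $R_N$ is the unipotent radical of a parabolic subgroup. The group $R_N$ is a Heisenberg group with center $\exp\bC N$ and abelianization $\mathbf{32}$.

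\subsection{Monodromy algebras}
The \emph{monodromy algebra} of a local system is the Lie algebra of the Zariski closure of its monodromy group. It is unchanged by dominant base change and by twists of finite order, and we make such changes without comment. For local systems of geometric origin it is semisimple \cite{DeII}.

\begin{lemma}\label{L:nil}
Let $\fm$ be a semisimple subalgebra of a complex simple Lie algebra $\mathfrak g$. If $\fm$ contains the nilradical $\fn$ of a proper parabolic subalgebra, then $\fm=\mathfrak g$.
\end{lemma}

\begin{proof}
The Killing form of $\mathfrak g$ is nondegenerate on $\fm$. If $\fm^\perp\ne0$, then it contains a nonzero $\fn$--invariant vector. But the centralizer of $\fn$ lies in $\fn\subset\fm$.
\end{proof}

\subsection{Convolution}\label{S:conv}
Let $A$ be a complex abelian variety. Convolution of complexes is $P*P'=Rm_*(P\boxtimes P')$, where $m$ is the sum map. The unit is the skyscraper $\delta_0$, and $P^\vee$ denotes the pull-back by $-1$ of the Verdier dual. A \emph{character} is a rank one local system $\xi$ on $A$. We need three results.
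\begin{itemize}
\item A perverse sheaf $P$ has $H^i(A,P\ot\xi)=0$ for $i\neq0$ and general $\xi$. Modulo those of Euler characteristic zero, perverse sheaves form a Tannakian category under convolution \cite{KW}.
\item A simple perverse sheaf of Euler characteristic zero is, up to a character twist and a shift, the pull-back of a simple perverse sheaf from a quotient of smaller dimension \cite{KW,We1}. By induction, every simple perverse sheaf has nonzero cohomology after some twist.
\item The component group of the Tannaka group $G(P)$ of a semisimple perverse sheaf is abelian, and its characters are given by skyscrapers at torsion points \cite{We2}. By Clifford theory, if $P$ is simple with nonzero Euler characteristic and its support is stable under no nonzero translation, then $G(P)^\circ$ acts irreducibly on the representation attached to $P$.
\end{itemize}

\begin{lemma}\label{L:tann}
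Let $P$ be a simple perverse sheaf of geometric origin such that $H^i(A,P\ot\xi)=0$ for all $i\ne0$ and \emph{all} $\xi$. Then the summands of the convolution products of $P$ and $P^\vee$ are perverse. They form a semisimple Tannakian category $\langle P\rangle$ with group $G(P)$, and each $\omega_\xi=H^0(A,-\ot\xi)$ is a fibre functor. Moreover,
\[
 (\omega_\xi(P)^{\ot n})^{G(P)}\ \cong\ \Hom(\delta_0,P^{*n})\ \cong\ \cH^0(P^{*n})_0 .
\]
\end{lemma}

\begin{proof}
By the decomposition theorem \cite{BBD}, each product is a sum of shifted simple perverse sheaves. By the K\"unneth formula, every twist of a summand has cohomology only in degree zero. Some twist has nonzero cohomology, so the summand has nonzero Euler characteristic. Taking $\xi$ general shows that its shift is zero. Thus $\langle P\rangle$ embeds in the Tannakian quotient category, and $\omega_\xi$ is a tensor functor by K\"unneth. Finally, the only simple perverse sheaves with $\cH^0\ne0$ are skyscrapers.
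\end{proof}

\section{The surfaces and their Hodge numbers}

\subsection{The construction}\label{S:constr}
Fix the line $\ell=\{z=0\}$. A subscript $\ell$ denotes restriction of a form to $\ell$. Call a quartic form $f$ \emph{admissible} if $Q\cap\ell$ consists of four distinct points $p_i$, and the tangent line at each $p_i$ cuts out $2p_i$ plus two distinct points. Let $\cU$ be the space of admissible $f$ with $Q$ smooth.

For $f\in\cU$, put $\Theta=\Sym^2Q$, and let $\iota$ be the involution of $\Theta$ sending $D$ to $\lambda_D\cdot Q-D$. The map $D\mapsto\lambda_D$ is finite of degree six, and \'etale over $\ell$. Hence
\[
 \Theta'\ =\ \{(D,v)\in\Theta\times\ell\ |\ v\in\lambda_D\}
\]
is the blow-up of $\Theta$ at the six points $p_i+p_j$. The fibre $C_v$ of $\Theta'\to\ell$ is a canonical divisor of $\Theta$, of arithmetic genus seven. Over $p_i$ it is $X_i\cup X_i'$, where $X_i=p_i+Q$ and $X_i'=\iota X_i$. These curves have intersection number two. They meet at the points $p_i+q$, with $q$ residual on the tangent line at $p_i$, so they meet transversally.

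The surface \eqref{E:S} is $S=\Theta'\times_\ell E$, where $E$ is the curve $y^2=f_\ell$. It is irreducible, and its singularities are eight nodes $y^2=st$ over the points of $X_i\cap X'_i$. The family of surfaces $S$ is topologically locally trivial over $\cU$.

\subsection{The local systems}\label{S:ls}
Let $Q^\circ=Q\setminus\ell$, and let $\cL$ be a rank one local system on $Q^\circ$ with monodromy $-1$ at each $p_i$. It induces a local system $\cL^{(n)}$ on $\Sym^nQ^\circ$, with stalk $\bigotimes\cL_{q_j}$ at $\sum q_j$.

On $\Theta'$, the local system $\cL^{(2)}$ extends across the exceptional curves, since each center of the blow-up lies on exactly two of the $X_i$. It is thus ramified only along the $X_i$, with monodromy $-1$. Its pull-back to $S$ therefore extends to $S^\circ$, with monodromy $-1$ on the link of each node. For a rank one local system $\chi$ on $E$, set
\[
 \bL\ =\ \cL^{(2)}\ot\chi .
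\]
The links have no cohomology with coefficients in $\bL$. So $j_!\bL=Rj_*\bL$ for $j:S^\circ\hookrightarrow S$, and $j_!\bL[2]$ is a simple perverse sheaf. If $\bL$ has finite order, then the associated cyclic cover $Y\to S$ is smooth, and $H^2(S^\circ,\bL)$ is an eigenspace in $H^2(Y,\bC)$.

A theta characteristic $\kappa$ is a square root of $\cO_Q(1)$, so $\sqrt z$ defines a quadratic local system $\cQ_\kappa$ on $Q^\circ$. Every $\cL$ has the form $\cQ_\kappa\ot L$, with $L$ a local system on $Q$.

\begin{lemma}\label{L:res}
Let $d\in\{1,2\}$. On the space of plane curves $C$ of degree $d$ containing no $p_i$, the pull-back of $\cL^{(4d)}$ by $C\mapsto C\cdot Q$ is the quadratic local system defined by the square root of $\Res(C_\ell,f_\ell)$.
\end{lemma}

\begin{proof}
This space is the complement of the four hyperplanes $C(p_i)=0$ in a projective space, and the resultant is the product of their equations. Both local systems have monodromy $-1$ around each hyperplane, and these loops generate the first homology group.
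\end{proof}

Let $\eta$ be the quadratic local system of the double cover $S\to\Theta'$. Since $\Res(\lambda_\ell,f_\ell)$ is the value of $f$ at $\lambda\cap\ell$, the case $d=1$ gives
\begin{equation}\label{E:dual}
 \cL^{(2)}\ot\iota^*\cL^{(2)}\ \cong\ \eta .
\end{equation}

Let $F_\cL$ be the extension by zero of $\cL^{(2)}$ to $\Theta$, and let $\sigma:S\to\Theta$ be the projection.

\begin{lemma}\label{L:push}
If $\chi=1$, then $R\sigma_*j_!\bL\cong F_\cL\op\iota^*F_{\cL^{-1}}$. Consequently
\[
 H^*(S^\circ,\bL)\ \cong\ \textstyle\bigwedge^2H^1(Q^\circ,\cL)\ \op\ \bigwedge^2H^1(Q^\circ,\cL^{-1}),
\]
placed in degree two.
\end{lemma}

\begin{proof}
The direct image on $\Theta'$ is the sum of $\cL^{(2)}$, extended by zero across the $X_i$, and $\cL^{(2)}\ot\eta$, extended by zero across the $X_i'$. By \eqref{E:dual}, the second summand is $\iota^*(\cL^{-1})^{(2)}$. On an exceptional curve, each summand is the extension by zero of a nontrivial rank one local system on $\bC^*$, and so has no cohomology. This proves the first claim. The second follows by taking $S_2$--invariants in the K\"unneth formula.
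\end{proof}

\begin{proposition}\label{P:hodge}
For all $\cL$ and $\chi$ we have $H^i(S^\circ,\bL)=0$ for $i\ne2$, and $\dim H^2(S^\circ,\bL)=56$. If $\cL$ and $\chi$ have finite order, then the Hodge numbers are $(12,32,12)$.
\end{proposition}

\subsection{Proof of Proposition \ref{P:hodge}}
The space $H^1(Q^\circ,\cL)$ has dimension eight. When $\cL$ has finite order, its Hodge numbers are $(4,4)$ by Riemann--Roch. So Lemma \ref{L:push} settles the case $\chi=1$. Twisting by $\chi$ changes neither the topological Euler characteristic nor the holomorphic Euler characteristics of the eigensheaves of differential forms. By duality, it remains to show that $H^1(S^\circ,\bL)=0$ when $\chi\neq1$.

Near $v=p_i$, the local system $\cL^{(2)}$ has monodromy $-1$ on the vanishing cycles of $C_v$. So it is nontrivial on the smooth fibres. Let $\mathcal R$ be the local system of the groups $H^1(C_v,\cL^{(2)})$, on an open subset of $\ell$. By the Leray spectral sequence, $H^1(S^\circ,\bL)$ injects into the space of flat sections of $e^*\mathcal R\ot\chi$.

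Choose a primitive class $\gamma\in H_1(E,\bZ)$ with $\chi(\gamma)\ne1$. The monodromy of binary quartics is $\SL_2(\bZ)$. We may therefore move $f$ in $\cU$ until it is close to a general quartic tangent to $\ell$ at a point $p$, with $\gamma$ as the vanishing cycle. Then $\gamma$ lifts the boundary of a small disc $\mathbb D\subset\ell$ containing two of the branch points, say $p_1,p_2$.

For $v\in\mathbb D$, the curve $C_v$ is close to the two-nodal curve $(p+Q)\cup\iota(p+Q)$. Removing neighborhoods of the nodes leaves two pieces $N$ and $N'$, and the family of these pieces is trivial over $\mathbb D$. For $v\in\partial\mathbb D$, the parts removed are annuli on which $\cL^{(2)}$ has monodromy $-1$. Hence
\[
 H^1(C_v,\cL^{(2)})\ =\ H^1(N,\cL^{(2)})\op H^1(N',\cL^{(2)}).
\]
On $N'\times\mathbb D$ the local system is unramified. On $N\times\mathbb D$ it is ramified along $N\times\{p_1,p_2\}$, with monodromy $-1$ along each. So $\mathcal R$ has trivial monodromy along $\partial\mathbb D$. Thus $\gamma$ acts on $e^*\mathcal R\ot\chi$ by the scalar $\chi(\gamma)\neq 1$, and there are no nonzero flat sections. \qed

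\section{The Tannaka group}

\subsection{Overview}
Let $J=\mathrm{Jac}(Q)$ and $A=J\times E$, with a ramification point of $e$ as the origin of $E$. Embed $\Theta$ in $J$ by $D\mapsto D-\kappa$. Then $S\subset A$, and $-1$ preserves $S$ and induces $\iota$ on $\Theta$. In this section $\bL_0$ denotes the local system of \S\ref{S:ls} for $\cL=\cQ_\kappa$ and $\chi=1$, and
\[
 P\ =\ j_!\bL_0[2].
\]
The twists of $\bL_0$ by the characters of $A$ are exactly the local systems $\bL$. By Proposition \ref{P:hodge}, Lemma \ref{L:tann} applies to $P$. By \eqref{E:dual}, $P\cong P^\vee$.

\begin{theorem}\label{T:tann}
For $f$ in a dense open subset of $\cU$, the group $G(P)$ is $E_7$.
\end{theorem}

\begin{corollary}\label{C:upper}
For all $\cL$ and $\chi$ of finite order, the monodromy algebra of $\cV$ is contained in $\fe_7$.
\end{corollary}

The theorem is proved in \S\ref{S:prftann}, from the next two lemmas. Write $V=\omega_\xi(P)$; the isomorphism class of $(G(P),V)$ does not depend on $\xi$.

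\begin{lemma}\label{L:sl8}
There is a homomorphism $\SL(W)\to G(P)$, with $\dim W=8$, under which $V\cong\bigwedge^2W\op\bigwedge^2W^\vee$.
\end{lemma}

\begin{lemma}\label{L:four}
For $f$ in a dense open subset of $\cU$, we have $\dim(V^{\ot4})^{G(P)}\ge4$.
\end{lemma}

\subsection{Proof of Lemma \ref{L:sl8}}
Embed $Q$ in $J$ using a class of degree one whose double is $\kappa$. Let $K$ be the extension by zero of $\cQ_\kappa[1]$. Lemma \ref{L:tann} applies to $K$, and $W=H^0(J,K)$ has dimension eight.

The sum map $Q\times Q\to\Theta$ is finite of degree two. So $K*K$ has two simple summands, and the one corresponding to $\bigwedge^2W$ is $F_{\cQ_\kappa}[2]$. It follows that $\End(W)$ has exactly two irreducible $G(K)$--summands. Since $G(K)^\circ$ acts irreducibly (\S\ref{S:conv}), its Lie algebra contains $\fsl(W)$. This is Larsen's alternative \cite{KaL}.

Direct image under $A\to J$ commutes with convolution. By Lemma \ref{L:push} it sends $P$ to $\bigwedge^2K\op\bigwedge^2K^\vee$. So it is a tensor functor $\langle P\rangle\to\langle K\rangle$, compatible with the fibre functors $\omega_1$, and it induces a homomorphism $G(K)\to G(P)$. \qed

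\subsection{Proof of Lemma \ref{L:four}}\label{S:four}
Let
\[
 F\ =\ \{(s_1,\dots,s_4)\in(S^\circ)^4\ |\ s_1+\dots+s_4=0\},\qquad s_i=(D_i,x_i).
\]
Every irreducible component of $F$ has dimension at least four. The stalk of $P^{*4}$ at the origin has $i$-th cohomology $H^{8+i}_c(F,\bL_0^{\boxtimes4})$.

Suppose that $\bL_0^{\boxtimes4}$ is generically trivial on a component $Z$ of dimension $d$. Let $Z^\circ\subset Z$ be a smooth dense subset that is open in $F$. The composite
\[
 H_c^{2d}(Z^\circ,\bL_0^{\boxtimes4})\to H_c^{2d}(F,\bL_0^{\boxtimes4})\to H_c^{2d}(Z,\bL_0^{\boxtimes4})
\]
is an isomorphism of one-dimensional spaces. Since $P^{*4}$ is perverse, $d=4$. Distinct components give independent classes. By Lemma \ref{L:tann}, it suffices to find four such components.

\subsubsection*{Three components from duality}
The locus $\{(s,-s,s',-s')\}$ is irreducible of dimension four, and $\bL_0^{\boxtimes4}$ is trivial on it by \eqref{E:dual}. It is a component of $F$ provided that the sum map is a submersion at one of its points. So we need $s,s'$ with $T_sS+T_{s'}S=T_0A$.

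Let $s=(D,x)$, where $2D$ is cut out by a bitangent. Then $\iota D=D$, and $\iota$ acts by $-1$ on $T_D\Theta$ while preserving the map $\Theta'\to\ell$. So this map is critical at $D$, and $T_sS=T_D\Theta$. Let $s'=(p_1+p_2,x')$ with $x'$ general. Then $T_{s'}S$ is the sum of $T_0E$ and a general line in $T_{p_1+p_2}\Theta$. The planes $T_D\Theta$ and $T_{p_1+p_2}\Theta$ in $T_0J$ are different, as they are annihilated by the canonical forms $\lambda_D$ and $z$ respectively. This gives the required pair. Permuting the factors yields three components.

\subsubsection*{A fourth component}
Every smooth quartic can be written as
\[
 f\ =\ C_0^2-\lambda_1\lambda_2\lambda_3\lambda_4 ,
\]
where the $\lambda_i$ are four distinct bitangents and $C_0$ is a conic through their points of contact \cite[Ch.~6]{Do}. As $\ell$ is general with respect to $Q$, the form $(C_0)_\ell$ has distinct roots. Let $2D_i=\lambda_i\cdot Q$, and let $x_i\in E$ be the point over $\lambda_i\cap\ell$ at which $y=C_0$. Then $\sum D_i$ is cut out by $C_0$, and $\sum x_i$ by $y-C_0$. This defines a point $z_0\in F$. It lies on none of the three components above, because the $\lambda_i$ are distinct. Let $Z$ be a component through $z_0$.

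At any point of $Z$, the divisors $\sum D_i$ and $\sum\iota D_i$ are cut out by conics $C$ and $C'$. Near $z_0$, the divisor $\sum x_i$ is cut out by $y-g$, where $g$ is a quadratic form on $\ell$. Put $\Lambda=\prod\lambda_{D_i}$. We take all these forms to have coefficients in the local ring of $Z$ at $z_0$, with $C=C'=C_0$ at $z_0$, and we scale $C'$ so that $CC'=\Lambda$ on $Q$. Then there are functions $c$ and $k$ with
\[
 CC'-\Lambda=cf,\qquad f_\ell-g^2=k\Lambda_\ell .
\]
Eliminating $\Lambda$ gives
\begin{equation}\label{E:key}
 (1+kc)\,f_\ell\ =\ g^2+k\,C_\ell C'_\ell .
\end{equation}
Taking the resultant with $C_\ell$, we obtain
\[
 (1+kc)^2\Res(C_\ell,f_\ell)\ =\ \Res(C_\ell,g)^2 .
\]
Suppose that $1+kc$ is not identically zero on $Z$. Then $\Res(C_\ell,f_\ell)$ is a square in the function field of $Z$. Generically, $\bL_0^{\boxtimes4}$ is the pull-back of $\cQ_\kappa^{(8)}$ by $\sum D_i=C\cdot Q$. So it is trivial by Lemma \ref{L:res}, as required.

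Suppose instead that $1+kc\equiv0$. By \eqref{E:key}, $g^2=-kC_\ell C'_\ell$. Near $z_0$ the forms $g$, $C_\ell$ and $C'_\ell$ are all close to $(C_0)_\ell$, whose roots are distinct, so they are proportional. Rescale $C$ and $C'$ so that both restrict to $g$. The first relation then becomes $f=CC'+k\Lambda$. Moreover $C-C'=2zu$, for a linear form $u$ that vanishes at $z_0$. Hence
\[
 f+z^2u^2\ =\ \big(\tfrac12(C+C')\big)^2+k\Lambda .
\]
For small $u$ the left side defines a smooth quartic, and the $\lambda_{D_i}$ are among its finitely many bitangents. So $u$ maps a neighborhood of $z_0$ in $Z$ to $\bC^3$ with finite fibres. This contradicts $\dim Z\ge4$. \qed

\subsection{Proofs of Theorem \ref{T:tann} and Corollary \ref{C:upper}}\label{S:prftann}
A translation preserving $S$ preserves $\Theta$, so it has the form $(0,b)$. It then preserves the general fibre $\{\pm x\}$ of $S\to\Theta$, so $b=0$. By \S\ref{S:conv}, $G(P)^\circ$ acts irreducibly on $V$. As $V$ is self-dual, $G(P)^\circ$ is semisimple.

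A nontrivial tensor decomposition of $V$ has a factor of dimension at most seven, on which $\fsl_8$ acts trivially. Each $\fsl_8$--constituent of $V$ would then be repeated, contrary to Lemma \ref{L:sl8}. So $G(P)^\circ$ is simple, of rank at least seven. By the Weyl dimension formula, the only such groups with an irreducible self-dual representation of dimension $56$ are $\Sp_{56}$, $\SO_{56}$ and $E_7$. The first two have only three independent invariants in $V^{\ot4}$, so Lemma \ref{L:four} excludes them. Finally $G(P)\subset\bG_m\cdot E_7$ preserves a bilinear form, so $G(P)=E_7$.

The corollary follows by the argument of \cite[Lemma 2.9]{LS}, which we recall. Let $\bL=\bL_0\ot\xi$. By generic base change, over a dense open subset of the base the spaces $\Hom(\delta_0,(P\ot\xi)^{*n})$, for $n=2,4$, form local systems that map to $\cV^{\ot n}$. By Lemma \ref{L:tann}, the images are the spaces of $E_7$--invariants. So the monodromy preserves these spaces, and therefore normalizes $E_7$. Since the monodromy algebra is semisimple, it lies in $\fe_7$. \qed

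\section{Nodal quartics and boundary components}\label{S:lower}

\subsection{Overview}
From now on $\cL$ and $\chi$ have finite order, and $\cL^2$ and $\chi^2$ are nontrivial. Let $\fm\subset\fe_7$ be the monodromy algebra of $\cV$.

Let $\Delta$ be the variety of admissible quartics with exactly one node $n$. Projection from $n$ presents the normalization of such a quartic as a double cover $h:\Sigma\to\ell$ of genus two. Suppose that $\cL$ is trivial on the vanishing cycle. Then it specializes to the nodal curve, and induces a local system $\cL'$ on $\Sigma\setminus\{p_1,\dots,p_4\}$. The curve
\[
 Z\ =\ \Sigma\times_\ell E
\]
is smooth of genus seven, and $\bM=\cL'\ot\chi$ extends to a local system on $Z$. It is nontrivial. Otherwise, applying the involution of $E$ would show that $\chi^2$ is trivial on the ramified double cover $Z\to E$, and hence on $E$. Therefore
\[
 U\ =\ H^1(Z,\bM)
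\]
has dimension twelve and Hodge numbers $(6,6)$.

Let $\tau$ be the hyperelliptic involution of $\Sigma$. The norm of $\cL'$ is the quadratic local system of $e$, so $\tau^*\cL'\cong\cL'^{-1}$ on $Z$. The involution of $E$ inverts $\chi$. Thus the product of the two involutions inverts $\bM$, and it gives $U$ a nondegenerate bilinear form. The form is symmetric or alternating, and is invariant under monodromy after a finite cover.

\begin{lemma}\label{L:U}
Assume $\cL'^2\ne1$. As the quartic moves in $\Delta$, the monodromy algebra of $U$ is the full algebra $\fso_{12}$ or $\fsp_{12}$ of this form. Moreover, the monodromy group contains a Zariski dense subgroup of the unipotent radical of a proper parabolic subgroup.
\end{lemma}

Let $\Gamma_\Delta$ be a sufficiently small finite index subgroup of the fundamental group of a punctured tubular neighborhood of $\Delta$. It acts on both $V$ and $U$.

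\begin{lemma}\label{L:sub}
Assume $\cL'^2\ne1$. Then $U$ is a composition factor of $V$ as a representation of $\Gamma_\Delta$.
\end{lemma}

\begin{lemma}\label{L:two}
After transport along a path in $\cU$, we may assume the following. The quartic is close to a general irreducible quartic with two nodes, $\cL$ is trivial on both vanishing cycles, and $\cL^2$ is nontrivial on the normalization.
\end{lemma}

The lemmas are proved in \S\ref{S:proofs}.

\subsection{Proof of Theorem \ref{T:E7}}\label{S:prfE7}
The Hodge numbers are given by Proposition \ref{P:hodge}. Place ourselves in the situation of Lemma \ref{L:two}. The discriminant has two transverse branches, giving commuting monodromy logarithms $N_1,N_2\in\fm$. Each branch gives a group $\Gamma_i=\Gamma_\Delta$ and a composition factor $U_i$.

By Lemmas \ref{L:U} and \ref{L:sub}, the Lie algebra of the Zariski closure of $\Gamma_i$ has a Levi subalgebra with a factor $\fd_i$ isomorphic to $\fso_{12}$ or $\fsp_{12}$. By \S\ref{S:E7}(b), $\fd_i\cong\fso_{12}$. The loop around the $i$-th branch is central in the fundamental group of the punctured neighborhood, so $N_i$ centralizes $\fd_i$.

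The operator $N_1$ is zero on $U_1$, but $N_2$ is not. Indeed, when the second node forms, $Z$ acquires two nodes, and $\bM$ is trivial on both vanishing cycles. The limit curve is irreducible. The local system $\bM$ is nontrivial on its normalization, by the argument used above for $Z$. So the two vanishing classes are independent, and $N_2$ has rank two on $U_1$ by the Picard--Lefschetz formula. The same holds with the indices exchanged. Hence $N_1$ and $N_2$ are linearly independent.

Suppose that $\fm\ne\fe_7$. By \S\ref{S:E7}(b), $\fm$ has a single simple ideal $\fso_{12}$, so $\fd_1=\fd_2$. Then $N_1$ and $N_2$ are independent commuting elements of the centralizer $\fsl_2$, which is impossible. \qed

\begin{remark}\label{R:bdry}
The proof shows that $N_i$ is a nonzero nilpotent element of a root $\fsl_2$. So it is a root vector, and $N_iV\cong U_i$. The limiting mixed Hodge structure on $\fe_7$ is therefore of type I in \cite[\S5.7]{KR}, the type of the boundary orbit of codimension one. By \cite[\S5.6]{KR}, its weight one graded piece is a pull-back of the Calabi--Yau variation of type $(1,15,15,1)$ in the list of Friedman and Laza \cite{FL}.
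\end{remark}

\subsection{Proofs}\label{S:proofs}

\begin{proof}[Proof of Lemma \ref{L:U}]
The method is that of point pushing, familiar from Prym representations \cite{Lo}. The space $U$ is defined over a finite cover of the space $\cC$ of data $(h:\Sigma\to\ell;\,p_1,\dots,p_4\in\Sigma)$, where the six branch points of $h$ and the four points $h(p_i)$ are distinct.

The map $\Delta\to\cC$ is dominant. Indeed, the quartic $z^2a_2+za_3+a_4$, with binary forms $a_i$ of degree $i$, gives the curve $s^2=a_3^2-4a_2a_4$ with the points $\{a_4=0,\ s=a_3\}$. Given the sextic and the four points, one finds $a_3$ by interpolation and then $a_2$ by division. So we may compute the monodromy on $\cC$.

Choose a primitive $\gamma\in H_1(E,\bZ)$ with $\chi(\gamma)=1$. Let the images of $p_1$ and $p_2$ collide in $\ell$, with vanishing cycle $\gamma$. After moving $p_1$ around a branch point of $h$ if necessary, $p_1$ and $p_2$ tend to the same point $x\in\Sigma$. Then $\cL'$ tends to a local system $\cL_0$ that is ramified only at $p_3$ and $p_4$. The curve $E$ tends to a nodal curve $E_0$. Its normalization $R\cong\bP^1$ is the double cover of $\ell$ branched at $h(p_3)$ and $h(p_4)$, and the node has preimages $x_\pm\in R$.

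Let $M$ be the direct image of $\cL_0$ under $\Sigma\times_\ell R\to R$. It has generic rank two, finite monodromy and twelve singular points. It is irreducible, because the conjugate of $\cL_0$ on $\Sigma\times_\ell R$ is $\cL_0^{-1}\not\cong\cL_0$. So $H=H^1(R,M)$ has dimension eight. Away from the branch points, $M$ is pulled back from $\ell$. Hence the stalks at $x_\pm$ are identified with one space $I$ of dimension two, and the involution $\epsilon$ of $R$ over $\ell$ acts on $H$.

The direct image of $\bM$ on $E$ tends to a sheaf $\cF$ on $E_0$. It is obtained from $M$ by gluing the stalks at $x_\pm$ by a map $\mu r$. Here $\mu$ is the value of $\chi$ on a cycle dual to $\gamma$, and $r$ is the involution of $I$ that is $-1$ on the sheet of $\Sigma$ containing $x$ and $+1$ on the other sheet. The sign arises because $\cL'$ differs from $\cL_0$ on the first sheet by the local system of $y$, whose two branches at the node are opposite. Since $\chi^2\neq 1$, we have $\mu\ne\pm1$. There is an exact sequence
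\[
 0\to I\to H^1(E_0,\cF)\to H\to0 .
\]
By Picard--Lefschetz theory, $H^1(E_0,\cF)$ is the kernel of the logarithm of the local monodromy on $U$, and $I$ is its image. So $I$ is isotropic and $H^1(E_0,\cF)=I^\perp$.

Now move $x$ along a loop, keeping the other points fixed. We use loops $c$ that lift to closed loops on a finite Galois cover $R'\to R$ that dominates $\Sigma\times_\ell R$ and trivializes $M$. The points $x_+$ and $x_-$ describe loops $c_+$ and $\epsilon c_+$ in $R$. Define $\varphi_c\in\Hom(H,I)$ by $\varphi_c(\alpha)=\int_{c_+}\alpha$. The monodromy of $c$ is trivial on $I$ and on $H$. Its off-diagonal part is the difference of the integrals along the two loops, compared by the gluing map. Up to an automorphism of $I$, this is
\[
 \varphi_c-\mu\,r\circ\varphi_c\circ\epsilon^* .
\]
The map $\varphi\mapsto r\varphi\epsilon^*$ is an involution and $\mu\ne\pm1$, so this expression is an invertible linear function of $\varphi_c$. The $\varphi_c$ span $\Hom(H,I)$. Indeed, $M$ is irreducible, so $H\ot I^\vee\to H^1(R',\bC)$ is injective by Schur's lemma, and $H_1(R',\bC)\to\Hom(H,I)$ is the dual map.

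Push these loops off the boundary into $\cC$. After taking powers, they preserve the form on $U$. They then lie in the unipotent radical of the stabilizer of $I$, and span its abelianization $\Hom(I^\perp/I,I)$. So they generate a Zariski dense subgroup of it. Now apply Lemma \ref{L:nil}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:sub}]
We work over a Zariski neighborhood of the general point of $\Delta$, after a finite cover. The curves $E$ form a smooth proper family there. Away from $\Delta$, let $\mathcal K$ be the direct image of $j_!\bL$ under $S\to E$. Up to a shift it is perverse on each $E$, since $\bL$ is nontrivial on the general fibre, and it has generic rank twelve. Nearby cycles commute with proper direct images. So the nearby cycles $\psi\cV$ along $\Delta$ are the fibrewise cohomology of $\psi\mathcal K$.

We first find a quotient of $\psi\mathcal K$ at a general point, lying over $v\in\ell$. The curve $C_v$ parameterizes the subschemes of length two in the fibres of the projection of $Q$ from $v$. This description also defines its limit $C_{v,0}$ for a nodal quartic $Q_0$. The line through $v$ and $n$ meets $Q_0$ in two further points $q,q'$, which form the fibre $h^{-1}(v)$. The curve $C_{v,0}$ has exactly two nodes, $n+q$ and $n+q'$. Near each of them, the family $C_v$ is isomorphic to the family of quartics near $n$. So the vanishing cycles, with coefficients in $\bL$, form the local system
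\[
 \Phi\ =\ e^*h_*\cL'\ot\chi ,
\]
up to a twist of finite order pulled back from $\Delta$. It is irreducible, because $\cL'^2\ne1$.

As $v$ tends to $p_i$, the curve $C_{v,0}$ degenerates to two copies of $Q_0$ crossing at two points, and $\cL^{(2)}$ has monodromy $-1$ on the corresponding vanishing cycles. So for general $v$ the curve $C_{v,0}$ is irreducible, and the local system is nontrivial on its normalization. Thus $H^2(C_{v,0},\bL)=0$, and the vanishing cycle sequence shows that $\psi\mathcal K$ generically surjects onto $\Phi$.

The middle extension of $\Phi$ is therefore a composition factor of the perverse sheaf $\psi\mathcal K$. Its fibrewise cohomology is $U$, in the middle degree. The other composition factors have total generic rank ten. In the two degrees adjacent to the middle, the cohomology of a perverse sheaf on $E$ has dimension at most its generic rank. Now write the class of $\psi\cV$, in the Grothendieck group of local systems on an open subset of $\Delta$, as the alternating sum of the cohomology of all these factors. Every negative term has rank at most ten. By Lemma \ref{L:U}, $U$ is irreducible of rank twelve, so it cannot cancel.
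\end{proof}

\begin{proof}[Proof of Lemma \ref{L:two}]
Write $\cL=\cQ_\kappa\ot L$. Let $q_\kappa$ be the quadratic form on $H_1(Q,\bZ/2)$ attached to $\kappa$, and let $\delta\subset Q^\circ$ be the vanishing cycle of a node. The Dehn twist in $\delta$ fixes $\cQ_\kappa$ if and only if $\cQ_\kappa(\delta)=1$. It fixes $q_\kappa$ if and only if $q_\kappa(\delta)=1$. These conditions are equivalent, so
\[
 \cL(\delta)\ =\ (-1)^{q_\kappa(\delta)+1}L(\delta).
\]
The character $L^2$ is nontrivial of finite order. So there is an orthogonal decomposition $H_1(Q,\bZ)=H_1\op H_2\op H_3$ into unimodular planes, with $L^2$ trivial on $H_1\op H_2$ and nontrivial on $H_3$. On $H_1$ and $H_2$, the right side above is $(-1)^{q'+1}$, where $q'$ is a quadratic form refining the intersection pairing. Such a form takes the value $1$ on each plane. Choose primitive classes $\delta_i\in H_i$, for $i=1,2$, with $q'(\delta_i)=1$.

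The monodromy group of smooth plane quartics is $\Sp_6(\bZ)$ \cite{Be}. Hence $\delta_1,\delta_2$ are the vanishing classes along some path to a general two-nodal quartic. The homology of its normalization is $H_3$.
\end{proof}

\section{The rational variation}

\subsection{Proof of Theorem \ref{T:main}(a,b)}
Take $\cL$ and $\chi$ of order four. Over a finite cover $B$ of an open subset of $\cU$, the local system $\bL$ extends to the total space with values in $\mu_4$. It defines a smooth projective family of cyclic covers $\pi:\mathcal Y\to B$. Let $t$ generate the covering group, and put
\[
 \cH\ =\ \ker(t^2+1)\ \subset\ R^2\pi_*\bQ .
\]
Then $\cH_\bC=\cV\op\overline\cV$. After a further finite cover, Theorem \ref{T:E7} shows that the Zariski closure of the monodromy of $\cV$ is $E_7$. So $\overline\cV\cong\cV^\vee\cong\cV$ as local systems. The Hodge decomposition of an irreducible polarizable complex variation is unique up to a shift \cite{DeF}, and $\cV$ and $\overline\cV$ have the same Hodge numbers. Hence $\cH_\bC\cong\cV\op\cV$ as variations. This proves (a).

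The $\bQ$--Zariski closure $G$ of the monodromy group $\Gamma$ of $\cH$ is thus a simply connected form of $E_7$. It is a normal subgroup of the generic MT group \cite{An}. The Hodge circle acts diagonally on $V\op V$, normalizes $G$, and has determinant one, so it lies in $G$. Therefore the generic MT group is $\bG_m\cdot G$. The rest of (b) follows from \S\ref{S:E7}(a). \qed

\subsection{Proof of Theorem \ref{T:main}(c)}
We use two results on a simple real algebraic group of real rank at least two.
\begin{itemize}
\item A discrete Zariski dense subgroup is an arithmetic lattice if it contains a lattice in the unipotent radical of a proper parabolic subgroup \cite{BM}.
\item A lattice has finite abelianization, and its $H^1$ with coefficients in any finite dimensional representation vanishes \cite[Ch.~IX]{Ma}.
\end{itemize}
The group $\Gamma$ preserves an integral lattice in $\cH$. So any subgroup of $\Gamma$ that is Zariski dense in a unipotent $\bQ$--group is a lattice in its real points.

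We keep the notation of \S\ref{S:prfE7}, and identify $\Gamma_i$ with its image in $\Gamma$. By Remark \ref{R:bdry}, $N_i$ is a rational root vector. Let $R_i=R_{N_i}$ be the Heisenberg group of \S\ref{S:E7}(c). The group $\Gamma_i$ centralizes $N_i$, and acts irreducibly on the abelianization of $R_i$. So if $\Gamma\cap R_i$ is not central in $R_i$, then it is Zariski dense in $R_i$, and $\Gamma$ is arithmetic. We show that this happens for $i=1$ or $i=2$.

Suppose that $\Gamma\cap R_1$ is central. The Levi quotient of the centralizer of $N_1$ has real Lie algebra $\fso^*(12)$, of real rank three, since $U_1$ has Hodge numbers $(6,6)$. The image $\Gamma'$ of $\Gamma_1$ in this quotient is discrete. By Lemma \ref{L:U} and the first result above, it is an arithmetic lattice.

Modulo the center of $R_1$, the group $\Gamma_1$ is the graph of a cocycle $\Gamma'\to\mathbf{32}$, which must be a coboundary. Hence $\Gamma_1\subset L_1\cdot\exp\bC N_1$ for a Levi factor $L_1\cong\Spin_{12}$. The commutator subgroup of $\Gamma_1$ is then Zariski dense in $L_1$. So $L_1$ is defined over $\bQ$, and this commutator subgroup is arithmetic in $L_1$.

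Write $N_2=N'+aN_1$ with $N'\in\mathrm{Lie}(L_1)$. We know that $N'$ has rank two on $U_1$, so it is a root vector. If $a\ne0$, then $N_2$ has rank at least $12$ on $\mathbf{12}\ot\mathbf 2$ and is nonzero on $\mathbf{32}'$. But $N_2$ has rank $12$ on $V$. So $N_2=N'$ is a rational root vector of $L_1$. The Heisenberg subgroup of $L_1$ with center $\exp\bC N_2$ is a $17$--dimensional $\bQ$--subgroup of $R_2$, and it meets $\Gamma$ in a lattice. Thus $\Gamma\cap R_2$ is not central.

So $\Gamma$ is a lattice in $G(\bR)$. Since it preserves an integral lattice, it is commensurable with $G(\bZ)$. \qed

\subsection{Proof of Corollary \ref{C:exc}}
The types $G_2$, $F_4$ and $E_6$ occur by \cite{dS,KLiM}, and $E_7$ occurs by Theorem \ref{T:main}. Suppose that $\fe_8$ occurs. The monodromy is integral and Zariski dense, so the corresponding $\bQ$--simple factor has a noncompact real factor of type $E_8$. The Hodge cocharacter is nontrivial on that factor. Every coefficient of the highest root of $E_8$ is at least two. So the eigenvalues of a nontrivial cocharacter, on any nontrivial representation, span an interval of length at least four. In weight two they span an interval of length at most two. \qed

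\end{document}
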